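\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\setlist[enumerate]{label=(\roman*)}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Ind}{\texttt{Independence}}
\newcommand{\UC}{\texttt{UCouple}}
\newcommand{\UI}{\texttt{UInduce}}
\newcommand{\lin}{\psi_{\mathrm{lin}}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Aut}{Aut}

\title{Unique inducibility, linear orders and palettes}
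\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A limit of combinatorial structures is uniquely $\ell$-inducible if its statistics do not change when it is sampled only along the cliques of an arbitrary $\ell$-uniform hypergraph. For $\ell=1$ this says that all induced substructures of linear size look alike. We determine all such objects, in every finite relational language and for every $\ell$: they are the ones built locally from a single linear order and independent random labels on the sets of size greater than $\ell$. This answers a question and proves a conjecture of Coregliano and Razborov. With several orders, we also describe the hierarchy that they proposed for the quasirandom permutation.

The proof has two further consequences. Every limit object has induced subobjects converging to a uniquely $1$-inducible one. Moreover, palette constructions determine the $\ell$-uniform Tur\'an densities of $k$-uniform hypergraphs for all $1\le\ell\le k-2$. This extends Lamaison's theorem to all the intermediate levels $\ell<k-2$.
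\end{abstract}

\section{Introduction}

Graph quasirandomness, which goes back to Thomason~\cite{Tho87} and to Chung, Graham and Wilson~\cite{CGW89}, has a hereditary side. A sequence of graphs is quasirandom exactly when all its induced subgraphs of linear size have asymptotically the same edge density. These subgraphs then share all their other statistics as well.

For other structures there are more ways of looking the same everywhere. A linear order does so with no randomness at all. A $3$-graph constructed by R\"odl~\cite{Rod86} mixes the two mechanisms: color the pairs in $[n]$ red or blue at random, and make $a<b<c$ an edge when $ab$ and $ac$ have different colors. Such \emph{palette constructions} supply the standard lower bounds in the Tur\'an problem of Erd\H{o}s and S\'os~\cite{ES82} for uniformly dense hypergraphs.

Coregliano and Razborov~\cite{CR23} introduced three hierarchies of quasirandomness properties for arbitrary structures,
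\[
\Ind[\ell]\implies\UC[\ell]\implies\UI[\ell].
\]
The first asks for an explicit construction from independent labels on sets of size greater than $\ell$. The last is the hereditary property described in the abstract. They announced a classification of $\UI[1]$ in arity $2$, and they closed their paper with three problems on the role of linear orders~\cite[Sct.~10]{CR23}. We address all three, and then turn to extremal questions.

\begin{description}
\item[Classification.] They asked whether every object in $\UI[\ell]$ can be defined from a linear order and an independent object in $\UC[\ell]$. They also conjectured an explicit form for $\UI[k-1]$ in arity at most $k$. Both statements hold, and $\UC[\ell]$ can be replaced with the stronger $\Ind[\ell]$ (Theorem~\ref{thm:structure} and Corollary~\ref{cor:top}). So order and independence are the only two mechanisms.

\item[Permutations.] The quasirandom permutation fails even $\UI[1]$. The third problem asks for a description of the larger classes obtained by adding more independent orders. At level $1$, the objects built from $d$ orders turn out to be those whose vertices can be placed in $[0,1]^d$ so that all boxes induce the same object. A similar description holds at every level (Theorem~\ref{thm:boxes}).

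\item[Unavoidability.] Every large graph has a nearly quasirandom induced subgraph of linear size (see~\cite{Rod86,CF12}). This remains true for all structures once ``quasirandom'' is read as $\UI[1]$ (Theorem~\ref{thm:unavoidable}).

\item[Tur\'an densities.] Reiher, R\"odl and Schacht~\cite{RRS18} studied the Tur\'an densities $\pi_\ell$ of $k$-graphs that are dense on the cliques of every $\ell$-graph. Lamaison~\cite{Lam24} proved that palettes determine $\pi_1$ for $k=3$, a result that underlies the recent solution of the uniform tetrahedron problem~\cite{KKL26}. A palette characterization is also known for $\ell=k-2$ and all $k$ (see~\cite[Sct.~9]{LL26a}). At the intermediate levels, Li and Liu~\cite{LL26b} recently characterized when $\pi_\ell$ vanishes. We show that palettes determine its value at every level (Theorem~\ref{thm:turan}). To our knowledge this is new for all $\ell<k-2$.
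\end{description}

All of this comes from one Ramsey-type statement, Theorem~\ref{thm:canon}. If we freeze the labels of the sets of size at most $\ell$ in the sample of a limit object, each finite set is left with its own rule for building a structure from the remaining labels. We would like all sets to use the same rule. Ramsey's Theorem does not apply to the rules, since they form a non-compact space. It does apply to their distributions, but passing to a limit then loses the rules. We therefore first record weak regularity decompositions of everything in sight as additional random variables. In the limit these become exact conditional independence relations, from which a single rule can be rebuilt.

We use the weak regularity argument of Frieze and Kannan~\cite{FK99}, Pestov's form of Ramsey's Theorem~\cite{Pes98}, and Kallenberg's representation of spreadable arrays~\cite{Kal92}. The closest work on omitting low-order labels, a question going back to Hoover~\cite{Hoo79}, is by Coregliano and Towsner~\cite{CT24}. They state a representation theorem for $\UC[\ell]$ in which each tuple carries its own random orientation. That hypothesis excludes the linear order, and we do not use their theorem.

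Section~\ref{sec:prelim} collects definitions and quoted results, and Section~\ref{sec:main} states our theorems. Section~\ref{sec:arrays} gives a relative form of Kallenberg's theorem, which is used in Section~\ref{sec:canon} to prove Theorem~\ref{thm:canon}. The classification is derived in Section~\ref{sec:uinduce} and the extremal results in Section~\ref{sec:turan}. Section~\ref{sec:concl} lists open problems.

\section{Preliminaries and notation}\label{sec:prelim}

We write $r(V)$ for the set of finite non-empty subsets of $V$, and $\binom{V}{>\ell}$ for those of size greater than $\ell$. Lebesgue measure is denoted by $\lambda$, and ``uniform'' means uniform on $[0,1]$ unless stated otherwise. Numbered references to~\cite{CR23} follow its arXiv version of December 2020.

\subsection{Model theory and limit theory}

We use the framework of~\cite{CR20}. Languages are finite and relational, theories are universal, and relations hold only on tuples of distinct vertices. The arity of a predicate $P$ is $k(P)$. A \emph{limit object} $\phi$ of a theory $T$ records the limiting induced density $\phi(M)$ of each finite model $M$ along a convergent sequence of models.

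Every $\phi$ has a \emph{representation} (a theon) $\cN$, consisting of Borel sets $\cN_P\subseteq[0,1]^{r([k(P)])}$. Its \emph{sample} $K$ on a countable set $V$ is defined from independent uniform \emph{labels} $(\theta_B)_{B\in r(V)}$. For an injection $\alpha\colon[k(P)]\to V$, the relation $P(\alpha)$ holds when $\alpha^*\theta\in\cN_P$, where $(\alpha^*\theta)_B=\theta_{\alpha(B)}$. The sample is almost surely a model of $T$, and $\PP[K|_{[m]}\cong M]=\phi(M)$ when $|M|=m$. We also allow the vertex labels to be uniform on $[0,1]^d$, which changes nothing up to measure isomorphism.

Given a representation and a model $M$ with $m$ vertices, put
\[
W_M^\ell=\PP\bigl[K|_{[m]}\cong M \bigm| \theta_B : B\subseteq[m],\ |B|\le\ell\bigr].
\]
This function is defined at every point by integrating out the other labels. If $U$ is a set of vertex labels of positive measure, the \emph{induced subobject} $\phi|_U$ is obtained by sampling all vertex labels from $U$.

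An \emph{open interpretation} $I$ defines the predicates of one theory by quantifier-free formulas of another, and $\phi^I$ is the resulting image of $\phi$. A \emph{coupling} of two objects is an object of the disjoint union of their theories that restricts to each of them. The coupling given by independent samples is written $\phi\otimes\psi$. The limit of linear orders is $\lin$.

\subsection{Quasirandomness properties}

Let $\ell\ge1$. Following~\cite{CR23}, we say that:
\begin{itemize}
\item $\phi\in\Ind[\ell]$ if some representation of $\phi$ ignores the labels $\theta_B$ with $|B|\le\ell$;
\item $\phi\in\UC[\ell]$ if $\phi\otimes\psi$ is the only coupling of $\phi$ with $\psi$ whenever $\psi$ has a representation using only those labels;
\item $\phi\in\UI[\ell]$ if every coupling of $\phi$ with a limit $\psi$ of $\ell$-graphs agrees with $\phi\otimes\psi$ on all models whose $\ell$-graph is complete.
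\end{itemize}

\begin{proposition}[\cite{CR23}]\label{prop:CR}
The following hold.
\begin{enumerate}
\item $\Ind[\ell]$ implies $\UC[\ell]$. If $\widehat\phi\in\UC[\ell]$, then $(\widehat\phi\otimes\lin)^I\in\UI[\ell]$ for every open interpretation $I$.
\item If $\phi\in\UI[\ell]$, then in every representation $W^\ell_M=\phi(M)$ a.e., for every $M$.
\item If all arities are at most $k$, every object in $\Ind[k-1]$ is an open interpretation of a quasirandom edge-coloring $\psi_{k,p}$ of the complete $k$-graph with finitely many colors.
\item If an object has a representation using only vertex labels, then each of its representations depends a.e.\ only on vertex labels.
\end{enumerate}
\end{proposition}

Item (i) combines Theorems~3.2, 3.3 and~3.10 of~\cite{CR23}. Item (ii) is their Lemma~6.12 when $|M|\le\ell$. For larger $M$, it follows by applying their Theorems~3.3 and~3.14 and Lemma~6.5 to the hypergraph whose edges are the copies of $M$. Items (iii) and (iv) are from their Theorem~3.12 and Proposition~4.2.

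\subsection{Palettes}

\begin{definition}
A \emph{$(d,\ell)$-palette} $\cP$ consists of Borel sets
\[
\cP_{P,\sigma}\subseteq[0,1]^{\binom{[k(P)]}{>\ell}},
\]
one for each predicate $P$ and each $d$-tuple $\sigma$ of linear orders on $[k(P)]$. Let $V$ be a set with $d$ linear orders, and take independent uniform labels $\theta_B$ for $B\in\binom{V}{>\ell}$. In the structure \emph{painted} by $\cP$ on $V$, the relation $P(\alpha)$ holds when $\alpha^*\theta\in\cP_{P,\sigma}$, where $\sigma$ is the pull-back of the orders along $\alpha$. Painting with $d$ independent, uniformly random orders defines a limit object $\phi_\cP$.
\end{definition}

\begin{lemma}\label{lem:palette}
A limit object $\phi$ of $T$ has the form $\phi_\cP$ for a $(d,\ell)$-palette $\cP$ if and only if $\phi=(\widehat\phi\otimes\lin^{\otimes d})^I$ for some $\widehat\phi\in\Ind[\ell]$ and some open interpretation $I$. In that case $\widehat\phi$ can be chosen with the same arities as $\phi$.
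\end{lemma}

\begin{proof}
Given $\widehat\phi$ and $I$, fix the orders $\sigma$ on the arguments of $P$. The formula $I(P)$ then becomes a condition on labels of sets of size greater than $\ell$, and this condition defines $\cP_{P,\sigma}$.

Conversely, given $\cP$, let $\widehat\phi$ have a predicate $P_\sigma$ represented by $\cP_{P,\sigma}$ for each pair $(P,\sigma)$. Take for its theory the one whose finite models are those of positive density. Let $I(P)$ say that, for some $\sigma$, the arguments are ordered as in $\sigma$ and satisfy $P_\sigma$. Each finite model of the combined theory has positive density in $\widehat\phi\otimes\lin^{\otimes d}$. Its image therefore has positive density in $\phi$ and satisfies $T$. So $I$ is an interpretation of $T$, and it yields $\phi$.
\end{proof}

For $k$-graphs, a $(1,\ell)$-palette amounts to a single set $\cP\subseteq[0,1]^{\binom{[k]}{>\ell}}$. A $k$-set is an edge when its labels, read along its increasing enumeration, lie in $\cP$. The edge density of $\phi_\cP$ is $\lambda(\cP)$.

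For the finite version, let $\cI=\{B\subseteq[k]:\ell<|B|<k\}$. A \emph{finite palette} is a set $Q\subseteq[q]^\cI$, and its density is $|Q|/q^{|\cI|}$. A $k$-graph $F$ is \emph{$Q$-colorable} if one can order $V(F)$ and color its subsets of sizes $\ell+1,\dots,k-1$ with $[q]$ so that the colors inside every edge, read along its increasing enumeration, form an element of $Q$.

For an $\ell$-graph $G$, let $K_k(G)$ be its set of $k$-cliques. A $k$-graph $H$ on $n$ vertices is \emph{$(\delta,\eta,\ell)$-dense} if
\[
|E(H)\cap K_k(G)|\ge\delta|K_k(G)|-\eta n^k
\]
for every $\ell$-graph $G$ on $V(H)$. The \emph{$\ell$-uniform Tur\'an density} $\pi_\ell(\cF)$ of a family $\cF$ is the supremum of the $\delta\in[0,1]$ such that, for every $\eta>0$, there are arbitrarily large $\cF$-free $(\delta,\eta,\ell)$-dense $k$-graphs. Here copies need not be induced. A limit object is \emph{$\cF$-free} if its sample almost surely is.

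\subsection{Three known theorems}

\begin{theorem}[Pestov~\cite{Pes98}]\label{thm:pestov}
Give $\Aut(\QQ,<)$ the topology of pointwise convergence on the discrete set $\QQ$. Then each of its continuous actions on a non-empty compact Hausdorff space has a fixed point.
\end{theorem}

The same holds for $\Aut(\QQ,<)^d$, by passing to the fixed points of one factor at a time.

\begin{theorem}[Kallenberg~\cite{Kal92}; see {\cite[Theorem~7.15]{Kal05}}]\label{thm:kallenberg}
Let $(R_E)$ be random elements of a standard Borel space, indexed by all finite $E\subseteq\NN$. Suppose that $(R_{\pi(E)})_E$ has the same law as $(R_E)_E$ for every strictly increasing $\pi\colon\NN\to\NN$. Then there are Borel functions $f_n$ such that $(R_E)_E$ has the law of
\[
\bigl(f_{|E|}(\xi_{E'}:E'\subseteq E)\bigr)_E .
\]
Here the $\xi_{E'}$, including $\xi_\emptyset$, are independent and uniform, and the arguments are arranged using the increasing enumeration of $E$.
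\end{theorem}

\begin{theorem}[Elek--Szegedy~\cite{ES12}]\label{thm:ES}
Let $(H_n)$ be $k$-graphs with $|H_n|\to\infty$. There is a representation $\cN$ of a subsequential limit of $(H_n)$ with the following property. For each $\ell<k$ and each $S_\ell$-invariant Borel set $\cG\subseteq[0,1]^{r([\ell])}$, there are $\ell$-graphs $G_n$ on $V(H_n)$ such that a subsequence of $(H_n,G_n)$ converges to the coupling represented by $(\cN,\cG)$.
\end{theorem}

This is their Euclidean correspondence: $\cN$ comes from a separable realization of the ultraproduct of the $H_n$, and $(G_n)$ is an internal set agreeing a.e.\ with the pull-back of $\cG$. We need it only for the statements about finite hypergraphs.

\section{Main results}\label{sec:main}

\begin{theorem}[Structure of $\UI$]\label{thm:structure}
The following are equivalent for $\ell\ge1$ and a limit object $\phi$ of any theory.
\begin{enumerate}
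\item $\phi\in\UI[\ell]$.
\item $\phi=\phi_\cP$ for some $(1,\ell)$-palette $\cP$.
\item $\phi=(\widehat\phi\otimes\lin)^I$ for some $\widehat\phi\in\Ind[\ell]$ and some open interpretation $I$.
\item $\phi=(\widehat\phi\otimes\lin)^I$ for some $\widehat\phi\in\UC[\ell]$ and some open interpretation $I$.
\end{enumerate}
\end{theorem}

The question in~\cite{CR23} was whether (i) implies (iv). Their conjecture for the top level allowed an action of $S_k$ on the colors, and the next statement shows that the trivial action is enough.

\begin{corollary}\label{cor:top}
Let $k\ge2$ and suppose that all arities are at most $k$. Then $\phi\in\UI[k-1]$ if and only if $\phi=(\psi_{k,p}\otimes\lin)^I$ for some quasirandom edge-coloring $\psi_{k,p}$ of the complete $k$-graph and some open interpretation $I$.
\end{corollary}

For $d=2$, the class in item (i) below is the one proposed in~\cite{CR23} to accommodate the quasirandom permutation $\lin\otimes\lin$.

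\begin{theorem}[Several orders]\label{thm:boxes}
The following are equivalent for $d,\ell\ge1$.
\begin{enumerate}
\item $\phi=(\phi'\otimes\lin^{\otimes(d-1)})^I$ for some $\phi'\in\UI[\ell]$ and some open interpretation $I$.
\item $\phi=\phi_\cP$ for some $(d,\ell)$-palette $\cP$.
\item $\phi$ has a representation with vertex labels in $[0,1]^d$ such that $\phi|_U=\phi$ for every measurable box $U=U_1\times\dots\times U_d$ of positive measure, and $W_M^\ell=W_M^1$ a.e.\ for every $M$.
\end{enumerate}
For each $\ell$, these classes increase strictly with $d$.
\end{theorem}

When $\ell=1$ the last condition in (iii) is vacuous. What remains is a form, valid in every theory, of Cooper's interval discrepancy for permutations~\cite{Coo04}.

\begin{theorem}[Unavoidability]\label{thm:unavoidable}
For every representation of a limit object $\psi$, there are sets $U_n$ of positive measure such that $\psi|_{U_n}$ converges to an object in $\UI[1]$.

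Consequently, for all $k\ge2$, $m$ and $\epsilon>0$ there is $c>0$ with the following property. Every $k$-graph $H$ with at least $1/c$ vertices has an induced subhypergraph on at least $\max\{m,c|H|\}$ vertices whose $m$-vertex densities are all within $\epsilon$ of those of $\phi_\cP$, for some $(1,1)$-palette $\cP$.
\end{theorem}

\begin{theorem}[Palettes determine all uniform Tur\'an densities]\label{thm:turan}
Let $1\le\ell\le k-2$, and let $\cF$ be a family of $k$-graphs, each having at least one edge. Then $\pi_\ell(\cF)$ is the largest edge density of an $\cF$-free object in $\UI[\ell]$, and this maximum is attained. If $\cF$ is finite, then $\pi_\ell(\cF)$ is also the supremum of the densities of the finite palettes $Q$ for which no member of $\cF$ is $Q$-colorable.
\end{theorem}

To state the result behind these theorems, let $X=\QQ^d$, and let $\Gamma=\Aut(\QQ,<)^d$ act on $X$ coordinatewise. A finite $A\subseteq X$ is \emph{generic} if any two of its points differ in every coordinate. The coordinates then give $d$ linear orders on $A$.

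A random structure $K$ on $X$ is \emph{$\ell$-driven} if there are independent uniform labels $\theta_B$, $B\in\binom{X}{>\ell}$, such that each finite restriction $K|_A$ is a Borel function of the labels with $B\subseteq A$. No symmetry is assumed, so the function may vary arbitrarily with $A$. Laws of random structures on $X$ are given the topology of convergence of finite marginals.

\begin{theorem}[Canonization]\label{thm:canon}
Let $K$ be an $\ell$-driven random structure on $X$. There are a $(d,\ell)$-palette $\cP$ and a law $\nu$ in the closure of the $\Gamma$-orbit of the law of $K$ with the following property. For every generic $A$, the marginal of $\nu$ on $A$ is the law of the structure painted by $\cP$ on $A$.
\end{theorem}

\section{Arrays over independent noise}\label{sec:arrays}

Let $J=J_1\sqcup\dots\sqcup J_p$ be a union of copies of $\QQ$, ordered so that $J_1<\dots<J_p$. The \emph{shape} of a finite $E\subseteq J$ is $(|E\cap J_i|)_{i\in[p]}$. Arrays in this section are indexed by all finite subsets of $J$, including $\emptyset$. Their entries lie in standard Borel spaces that may depend on the shape.

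An array is \emph{invariant} if its law is preserved by $\prod_i\Aut(J_i,<)$. An array $Z$ is a \emph{local factor} of an array $\xi$ if
\[
Z_E=f(\xi_{E'}:E'\subseteq E),
\]
where $f$ is Borel and depends only on the shape of $E$, and the arguments are arranged using the order of $E$.

We need to represent an invariant array without discarding noise that is already present. The following lemma is modeled on the Hoover--Kallenberg equivalence theorem~\cite[Theorem~7.28]{Kal05} and on~\cite[Proposition~4.3]{CR23}.

\begin{lemma}\label{lem:relative}
Let $(V_E,Z_E)_E$ be an invariant array in which the $V_E$ are mutually independent. Let $\eta$ be an array of independent uniform variables that is independent of $V$. Then there is a local factor $Z^*$ of $(V,\eta)$ such that $(V,Z^*)$ has the same law as $(V,Z)$.
\end{lemma}

\begin{proof}
We first represent $(V,Z)$ as a local factor of some noise. Identify each $J_i$ with $\QQ\supseteq\NN$. Given a finite $E\subseteq\NN$, split it into consecutive, possibly empty, blocks $E_1<\dots<E_p$, and place $E_i$ in $J_i$. Let $R_E$ list the entries of $(V,Z)$ at the resulting sets, over all such splittings. By invariance, Theorem~\ref{thm:kallenberg} applies to $R$. Let $f_n$ be the functions it provides.

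Take independent uniform variables $\xi_E$ for finite $E\subseteq J$. At each $E$, keep the component of $f_{|E|}(\xi_{E'}:E'\subseteq E)$ that corresponds to the shape of $E$. Every finite part of $J$ embeds increasingly into $\NN$, so this array has the same finite marginals as $(V,Z)$. We may thus assume that $(V,Z)$ is a local factor of $\xi$.

Write $\xi_{<E}=(\xi_{E'})_{E'\subsetneq E}$. We claim that $V_E$ is independent of $\xi_{<E}$. This is trivial for $E=\emptyset$, so let $E\ne\emptyset$, and let $h$ be bounded with $\EE h(V_E)=0$. For each $a\in E$ choose $a'>a$ in the same $J_i$ and below the next element of $E$. For $S\subseteq E$, let $E^S$ be obtained by replacing each $a\in S$ with $a'$. All these sets have the same shape, so $h(V_{E^S})$ is obtained from $h(V_E)$ by renaming variables.

Suppose that, for each $a\in E$, $g_a$ is a function of $(\xi_{E'})_{E'\subseteq E\setminus\{a\}}$ with $|g_a|\le1$. One application of Cauchy--Schwarz for each $a\in E$ gives the usual box norm inequality (as in~\cite{Gow07}):
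\[
\Bigl|\EE\Bigl[h(V_E)\prod_{a\in E}g_a\Bigr]\Bigr|^{2^{|E|}}
\le\EE\prod_{S\subseteq E}h(V_{E^S}).
\]
The right side is zero because the $V_{E^S}$ are independent and $\EE h(V_{E^S})=0$. The products $\prod_a g_a$ span a dense subspace of $L^2(\xi_{<E})$, which proves the claim.

Finally, we reverse the roles of $\xi$ and $V$. For each shape, choose a Borel function $s$ that samples $\xi_E$ from its conditional law given $(\xi_{<E},V_E)$, using one further uniform variable. Define recursively
\[
\xi'_E=s(\xi'_{<E},V_E,\eta_E).
\]
Then $\xi'$ is a local factor of $(V,\eta)$.

The arrays $(V,\xi')$ and $(V,\xi)$ have the same law, by induction on the size of the index. Indeed, condition either array on all its entries of size less than $n$. The entries of size $n$ are then independent. By the claim, in both arrays $V_E$ keeps its unconditional law, and the second component is drawn from the kernel sampled by $s$. We obtain $Z^*$ by applying to $\xi'$ the functions that produce $Z$ from $\xi$.
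\end{proof}

\section{Canonization}\label{sec:canon}

In this section we prove Theorem~\ref{thm:canon}. Let $\Lambda=[d]\times\QQ$, with the natural action of $\Gamma$. For finite $D\subseteq X$ put
\[
\supp D=\{(i,x_i):x\in D,\ i\in[d]\}.
\]
An element of $\Gamma$ that maps a finite subset of $\Lambda$ onto itself fixes it pointwise. In particular, the stabilizer of $D$ is the pointwise stabilizer of $\supp D$.

We will attach a random variable to each element of a countable set $\cJ$ of \emph{indices}. Every index has a \emph{base}, which is a finite subset of $X$, and a \emph{context}, which is a finite subset of $\Lambda$ containing the support of the base. The base records which labels the variable may use. The context records which coordinates were consulted in choosing it. The set $\cJ$ is generated by two rules.
\begin{itemize}
\item Each $A\in r(X)$ is an index, with base $A$ and context $\supp A$.
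\item Let $D\in r(X)$, let $w$ be a finite sequence of indices whose bases are contained in $D$, and let $n\ge1$, $j\in[n^2]$ and $a\in D$. Then $(D,w,n,j,a)$ is an index with base $D\setminus\{a\}$. Its context is the union of $\supp D$ and the contexts of the entries of $w$.
\end{itemize}
The group $\Gamma$ acts on $\cJ$, compatibly with bases and contexts. The image of an index under $\gamma$ depends only on the restriction of $\gamma$ to its context.

For an array $Y=(Y_\alpha)_{\alpha\in\cJ}$, let $Y[D]$ be its part with base $D$, and let $Y[D,C]$ be its part with base $D$ and context $C$. Put $Y[{<}D]=(Y[D'])_{D'\subsetneq D}$.

The lexicographic order on $X$ is $\Gamma$-invariant. Using it, we identify a structure on a finite set $A\subseteq X$ with one of the finitely many structures on $[|A|]$. We encode the latter by distinct numbers in $[0,1]$.

\begin{lemma}\label{lem:regular}
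Let $K$ be $\ell$-driven. There is a random array $Y\in[-1,1]^\cJ$ with $\Gamma$-invariant law such that the following hold.
\begin{enumerate}
\item The entries $Y_A$, $A\in r(X)$, encode the finite restrictions of a random structure on $X$ whose law $\nu$ lies in the orbit closure of the law of $K$.
\item $Y[D]$ is almost surely constant if $|D|\le\ell$.
\item For each $D\ne\emptyset$, the part $Y[D]$ is conditionally independent of $(Y[D'])_{D'\not\supseteq D}$ given $Y[{<}D]$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with an array that is not invariant, in which each $Y_\alpha$ is a function of the labels $\theta_B$ with $B$ contained in the base of $\alpha$. Let $Y_A$ be the code of $K|_A$. For a sequence $w$ of indices, write $Y_w$ for the product of the corresponding entries.

Fix $D,w,n$ as in the second rule, with $Y_w$ already defined. Call a function a \emph{test} if it has the form $\prod_{a\in D}g_a$, where $|g_a|\le1$ and $g_a$ depends only on labels of subsets of $D\setminus\{a\}$. We run the Frieze--Kannan argument, starting with the remainder $R=Y_w$. As long as some test $g$ has $c=\EE[Rg]$ with $|c|>1/n$, replace $R$ with $R-cg$. Since
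\[
\EE(R-cg)^2=\EE R^2-2c^2+c^2\,\EE g^2\le\EE R^2-c^2,
\]
there are at most $n^2$ steps. We also have $|c|\le\|R\|_2\le1$, so $cg$ is itself a test. Let $Y_{(D,w,n,j,a)}$, $a\in D$, be the factors of the test subtracted at step $j$, or zero if there is no such step. This completes the recursive definition of the array.

Put
\[
S_{D,w,n}=\sum_{j=1}^{n^2}\prod_{a\in D}Y_{(D,w,n,j,a)}.
\]
For every sequence $w'$ of indices none of whose bases contains $D$, we have
\begin{equation}\label{eq:regular}
\EE(Y_w-S_{D,w,n})^2\le1,
\qquad
\bigl|\EE\bigl[(Y_w-S_{D,w,n})Y_{w'}\bigr]\bigr|\le\frac1n.
\end{equation}
To see the second inequality, note that each base occurring in $w'$ misses some $a\in D$. So $Y_{w'}$ becomes a test once all labels $\theta_B$ with $B\not\subseteq D$ are fixed, while $Y_w-S_{D,w,n}$ does not depend on those labels.

The group $\Gamma$ acts on the compact space of probability measures on $[-1,1]^\cJ$. The action is continuous because contexts are finite. By Theorem~\ref{thm:pestov}, the orbit closure of the law just constructed contains a fixed point. From now on $Y$ has this law.

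The inequalities~\eqref{eq:regular} form a $\Gamma$-invariant family of closed conditions on the law, so they still hold. The same is true of the vanishing of the variances in (ii). It is also true of the requirement that the $Y_A$ be codes compatible under restriction. Decoding is continuous and commutes with $\Gamma$, so we obtain (i) and (ii).

For (iii), fix $D$ and $w$. The variables $S_{D,w,n}$ are functions of $Y[{<}D]$ and have $L^2$-norm at most $2$. Let $S$ be a weak limit of a subsequence of them. Then $S$ is a function of $Y[{<}D]$, and~\eqref{eq:regular} gives $\EE[(Y_w-S)Y_{w'}]=0$ for all $w'$ as above. Polynomials in bounded random variables are dense in the $L^2$-space that those variables generate. Hence
\[
\EE\bigl[Y_w\bigm|(Y[D'])_{D'\not\supseteq D}\bigr]=S.
\]
This conditional expectation therefore depends only on $Y[{<}D]$. The monomials $Y_w$ include all monomials in $Y[D]$, and (iii) follows.
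\end{proof}

An entry of $Y$ with a small base may still have a large context. The next lemma moves this dependence into fresh noise attached to the context. Take independent uniform variables
\[
v_{D,C}\qquad\bigl(D\in\tbinom{X}{>\ell},\quad \supp D\subseteq C\subseteq\Lambda,\quad C\text{ finite}\bigr).
\]

\begin{lemma}\label{lem:rebuild}
There is a Borel map $v\mapsto Y^*$ commuting with $\Gamma$ such that $Y^*$ has the same law as $Y$, and each $Y^*[D,C]$ depends only on the $v_{D',C'}$ with $D'\subseteq D$ and $C'\subseteq C$.
\end{lemma}

\begin{proof}
Let $\kappa_D$ be the conditional law of $Y[D]$ given $Y[{<}D]$. A set of size $n$ is contained in no other set of size at most $n$. So Lemma~\ref{lem:regular}(iii) and the chain rule give the following description of the law of $Y$.
\begin{itemize}
\item[$(*)$] Given all parts with bases of size less than $n$, the parts $Y[D]$ with $|D|=n$ are independent, with respective laws $\kappa_D(Y[{<}D])$.
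\end{itemize}

We define $Y^*[D]$ by induction on $n=|D|$. For $n\le\ell$ we use the constants from Lemma~\ref{lem:regular}(ii). They respect the action of $\Gamma$ because the law of $Y$ is invariant.

Let $n>\ell$, and choose one set $D$ from each $\Gamma$-orbit of $n$-sets. Write $v[{<}D]$ for the family of all $v_{D',C'}$ with $D'\subsetneq D$. It determines $Y^*[{<}D]$. Conditionally on $v[{<}D]$, draw $Y'[D]$ with law $\kappa_D(Y^*[{<}D])$.

The law of $(v[{<}D],Y'[D])$ is invariant under the stabilizer $\Gamma_D$ of $D$. Indeed, the law of $v[{<}D]$ is invariant, and the map defining $Y^*[{<}D]$ commutes with $\Gamma_D$. Also, each element of $\Gamma_D$ commutes almost surely with $\kappa_D$, by the invariance of the law of $Y$.

The set $J=\Lambda\setminus\supp D$ is a finite union of intervals, each isomorphic to $\QQ$, and $\Gamma_D$ is the product of their automorphism groups. For finite $E\subseteq J$ put
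\[
V_E=\bigl(v_{D',C'}:D'\subsetneq D,\ C'\setminus\supp D=E\bigr),
\qquad
Z_E=Y'[D,\supp D\cup E].
\]
We use $\Gamma_D$ to identify the coordinates of these entries for different sets $E$ of the same shape. The $V_E$ are disjoint, possibly empty, parts of $v[{<}D]$ that together exhaust it. In particular they are independent.

Apply Lemma~\ref{lem:relative} with $\eta_E=v_{D,\supp D\cup E}$, and define $Y^*[D,\supp D\cup E]=Z^*_E$. This entry uses only variables whose bases lie in $D$ and whose contexts lie in $\supp D\cup E$, as required. The conditional law of $Y^*[D]$ given $v[{<}D]$ is $\kappa_D(Y^*[{<}D])$.

The definition commutes with $\Gamma_D$, so it extends unambiguously to the orbit of $D$. Different $n$-sets use disjoint families of new variables. Thus $Y^*$ satisfies $(*)$ at level $n$, and the induction is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:canon}]
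Let $\nu$ and $Y^*$ be given by the two lemmas. Let $A$ be a finite set with $d$ linear orders, and realize it as a generic subset of $X$. The entry $Y^*_A$ encodes a structure on $A$ whose law is the marginal of $\nu$. It uses only the $v_{D,C}$ with $D\subseteq A$ and $C\subseteq\supp A$.

Assign each such pair $(D,C)$ to the set $B$ of those points of $A$ that have a coordinate in $C$. Then $B\supseteq D$, so $|B|>\ell$. Since $A$ is generic, we can identify $\supp B$ with $[d]\times B$. The pairs assigned to $B$ form a finite family that is described without reference to $A\setminus B$, and whose size depends only on $|B|$. Enumerate this family in a fixed way using the first order on $B$. We can then produce all its variables from a single uniform label $\theta_B$, by a fixed measure-preserving map from $[0,1]$ to a cube.

We now have a rule that constructs a structure on $A$ from the orders and the labels $(\theta_B)_{B\in\binom{A}{>\ell}}$. Because $v\mapsto Y^*$ commutes with $\Gamma$, the rule does not depend on the realization of $A$, and it commutes with bijections that preserve the orders. By Lemma~\ref{lem:regular}(i), it almost surely commutes with restriction to subsets.

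Let $\cP_{P,\sigma}$ be the set of labels for which the rule, applied to $[k(P)]$ with the orders $\sigma$, makes $P(1,\dots,k(P))$ true. The structure painted by $\cP$ on any generic $A$ almost surely coincides with the one given by the rule.
\end{proof}

\section{Unique inducibility}\label{sec:uinduce}

We prove the main implication for all $d$ at once.

\begin{proposition}\label{prop:boxes}
If $\phi$ satisfies item (iii) of Theorem~\ref{thm:boxes}, then $\phi=\phi_\cP$ for some $(d,\ell)$-palette $\cP$.
\end{proposition}

\begin{proof}
Fix a model $M$ with $m$ vertices, and write the label of vertex $j$ as $(x^1_j,\dots,x^d_j)$. The hypothesis on boxes says that
\begin{equation}\label{eq:box}
\int\bigl(W_M^1-\phi(M)\bigr)\prod_{i=1}^d\prod_{j=1}^m f_i(x^i_j)\,dx=0
\end{equation}
whenever $f_1,\dots,f_d$ are indicator functions. Indicators are weak-$*$ dense among functions with values in $[0,1]$, and tensor products of bounded weak-$*$ convergent sequences converge weak-$*$. So~\eqref{eq:box} holds whenever $0\le f_i\le1$.

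Substitute $f_i=\sum_{j=1}^m t_{ij}f_{ij}$, where $0\le f_{ij}\le1$ and the $t_{ij}\ge0$ are small, and take the coefficient of $\prod_{i,j}t_{ij}$. We find that the symmetrization of $W_M^1-\phi(M)$ over $(S_m)^d$ is orthogonal to every product $\prod_{i,j}f_{ij}(x^i_j)$. Hence
\begin{equation}\label{eq:sym}
\frac1{(m!)^d}\sum_{\tau_1,\dots,\tau_d\in S_m}
W_M^1\bigl((x^i_{\tau_i(j)})_{i,j}\bigr)=\phi(M)\qquad\text{a.e.}
\end{equation}

Choose independent uniform numbers $x^i_t$ for $(i,t)\in\Lambda$, and give the point $(t_1,\dots,t_d)\in X$ the vertex label $(x^1_{t_1},\dots,x^d_{t_d})$. Give all larger finite subsets of $X$ independent uniform labels. The representation of $\phi$ then defines a structure $K$ on $X$. On each generic set, the labels have the same joint law as in an ordinary sample.

For $m$-sets $C_1,\dots,C_d\subseteq\QQ$, a \emph{transversal} is a generic $m$-set whose coordinate projections are $C_1,\dots,C_d$. Freeze all labels of sets of size at most $\ell$. By~\eqref{eq:sym} and the equality $W^\ell_M=W^1_M$, almost every choice of the frozen labels satisfies
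\begin{equation}\label{eq:transversal}
\operatorname*{average}_{A\text{ transversal}}\ \PP[K|_A\cong M]=\phi(M)
\end{equation}
for all $M$ and all $C_1,\dots,C_d$. Here we used that there are only countably many conditions.

Fix such a choice. The structure $K$ is now $\ell$-driven, and the equations~\eqref{eq:transversal} are closed conditions on its law that are permuted by $\Gamma$. They therefore hold for the law $\nu$ given by Theorem~\ref{thm:canon}. A uniformly random transversal, with its points numbered at random, carries $d$ independent, uniformly random orders. So the left side of~\eqref{eq:transversal}, computed under $\nu$, is $\phi_\cP(M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
If $\phi\in\UI[\ell]$, then Proposition~\ref{prop:CR}(ii) gives $W^\ell_M=W^1_M=\phi(M)$ a.e. Thus Proposition~\ref{prop:boxes} applies with $d=1$, and (i) implies (ii). Lemma~\ref{lem:palette} shows that (ii) implies (iii). The implications from (iii) to (iv) and from (iv) to (i) are Proposition~\ref{prop:CR}(i).
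\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:top}]
If $\phi\in\UI[k-1]$, then Theorem~\ref{thm:structure} and Lemma~\ref{lem:palette} give $\widehat\phi\in\Ind[k-1]$ with arities at most $k$. Apply Proposition~\ref{prop:CR}(iii) to $\widehat\phi$ and compose the interpretations. The converse holds because $\psi_{k,p}\in\Ind[k-1]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boxes}]
Items (i) and (ii) are equivalent by Theorem~\ref{thm:structure} and Lemma~\ref{lem:palette}. Proposition~\ref{prop:boxes} shows that (iii) implies (ii).

Assume (ii), and represent $\phi_\cP$ by reading the $d$ orders from the coordinates of the vertex labels. This representation ignores the labels of sizes $2,\dots,\ell$. Inside any box of positive measure, the orders remain independent and uniformly random. This proves (iii).

For strictness, note that $\lin^{\otimes(d+1)}$ is given by a $(d+1,\ell)$-palette. Suppose that it were also given by a $(d,\ell)$-palette. By Proposition~\ref{prop:CR}(iv), each set $\cP_{P,\sigma}$ would be null or conull. Then at most $2^d$ labeled structures on two vertices would have positive probability, whereas $\lin^{\otimes(d+1)}$ has $2^{d+1}$ of them.
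\end{proof}

\section{Unavoidability and Tur\'an densities}\label{sec:turan}

In this section $d=1$, so $X=\QQ$ and every finite set is generic.

\begin{proof}[Proof of Theorem~\ref{thm:unavoidable}]
Sample $\psi$ on $\QQ$ and freeze the vertex labels $(x_t)_{t\in\QQ}$. Almost every choice has the following properties. The $x_t$ are distinct points of $(0,1)$. Each tuple of them with distinct indices is a Lebesgue point of all the functions $W^1_M$ with that number of variables. Finally, the conditional sample is almost surely a model of the theory.

Fix such a choice and apply Theorem~\ref{thm:canon} with $\ell=1$. We obtain a $(1,1)$-palette $\cP$. The object $\phi=\phi_\cP$ belongs to the same theory, and it lies in $\UI[1]$ by Theorem~\ref{thm:structure}.

Under $\nu$, the isomorphism type of the restriction to any finite set is distributed according to $\phi$. Since $\nu$ lies in the orbit closure, for each $n$ there is an $n$-set $C\subseteq\QQ$ such that
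\[
\bigl|W^1_M((x_t)_{t\in A})-\phi(M)\bigr|\le1/n
\]
for all $A\subseteq C$ and all $M$ with $|M|=|A|$.

Let $U_n$ be the union of disjoint intervals of radius $\rho$ centered at the points $x_t$, $t\in C$. With probability at least $1-m^2/n$, a sample of $m$ vertex labels from $U_n$ falls into $m$ different intervals. By the choice of Lebesgue points, we can take $\rho$ so small that
\[
\bigl|\psi|_{U_n}(M)-\phi(M)\bigr|\le\frac{|M|^2+2}{n}\qquad(|M|\le n).
\]
Hence $\psi|_{U_n}$ converges to $\phi$.

For the finite statement, suppose that $H_n$ is a counterexample for $c=1/n$, for every $n$. Let $\psi$ be the limit given by Theorem~\ref{thm:ES}, with the representation provided there. Choose a Borel set $U$ of positive measure such that the $m$-vertex densities of $\psi|_U$ are within $\epsilon/2$ of those of some $\phi_\cP$. Theorem~\ref{thm:ES}, applied with $\ell=1$ and $\cG=U$, gives subsets of $V(H_n)$ along a subsequence. Their relative sizes tend to $\lambda(U)>0$, and the subhypergraphs they induce converge to $\psi|_U$. This is a contradiction for large $n$.
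\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:turan}]
By Theorem~\ref{thm:structure}, the hypergraph limits in $\UI[\ell]$ are exactly the objects $\phi_\cP$ with $\cP\subseteq[0,1]^{\binom{[k]}{>\ell}}$.

\medskip\noindent\emph{The lower bound.}
Suppose that $\phi_\cP$ is $\cF$-free, and let $H$ be painted by $\cP$ on $[n]$. Then $H$ is almost surely $\cF$-free. For a fixed $\ell$-graph $G$, the number $|E(H)\cap K_k(G)|$ has mean $\lambda(\cP)|K_k(G)|$. Changing one label $\theta_B$ alters it by at most $n^{k-|B|}$, and the squares of these bounds sum to at most $kn^{2k-\ell-1}$. By the bounded differences inequality, a deviation of $\eta n^k$ from the mean has probability at most
\[
2\exp(-2\eta^2n^{\ell+1}/k).
\]
There are at most $2^{n^\ell}$ choices of $G$. So $H$ is $(\lambda(\cP),\eta,\ell)$-dense with probability tending to $1$, and $\pi_\ell(\cF)\ge\lambda(\cP)$.

\medskip\noindent\emph{The upper bound.}
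Put $\delta=\pi_\ell(\cF)$. Choose $\cF$-free $(\delta_n,\eta_n,\ell)$-dense $k$-graphs $H_n$ with $\delta_n\to\delta$, $\eta_n\to0$ and $|H_n|\to\infty$. Let $\cN$ be given by Theorem~\ref{thm:ES}, and let $\psi$ be the object it represents. Then $\psi$ is $\cF$-free. Moreover, for every $S_\ell$-invariant Borel set $\cG$,
\begin{equation}\label{eq:dense}
\PP\bigl[[k]\text{ is an edge and a }\cG\text{-clique}\bigr]
\ge\delta\,\PP\bigl[[k]\text{ is a }\cG\text{-clique}\bigr].
\end{equation}
We must find an $\cF$-free object in $\UI[\ell]$ of edge density at least $\delta$.

If $\ell=1$, then~\eqref{eq:dense} says that every $\psi|_U$ has edge density at least $\delta$. These subobjects are also $\cF$-free. Both properties pass to limits, so Theorem~\ref{thm:unavoidable} gives the required object.

Let $\ell\ge2$, and write $W=W^\ell_M$, where $M$ is a single edge. We claim that $W\ge\delta$ a.e. Let $x$ be a Lebesgue point of $W$ in the interior of its domain, with distinct vertex coordinates. Take $\rho$ so small that the intervals of radius $\rho$ around those coordinates are disjoint. Put
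\[
\cG=\bigl\{y\in[0,1]^{r([\ell])}:\|y-\alpha^*x\|_\infty<\rho
\text{ for some injection }\alpha\colon[\ell]\to[k]\bigr\}.
\]
In a $\cG$-clique on $[k]$, each vertex label lies in one of the $k$ intervals. Since $\ell\ge2$, different vertices use different intervals, so the vertex labels determine a permutation $\tau\in S_k$. It follows that $[k]$ is a $\cG$-clique exactly when its labels of size at most $\ell$ lie within $\rho$ of $\tau^*x$ for some $\tau\in S_k$. As $W$ is a.e.\ symmetric, \eqref{eq:dense} shows that its average on the cube of radius $\rho$ around $x$ is at least $\delta$. Letting $\rho\to0$ proves the claim.

Now sample $\cN$ on $\QQ$ and freeze the labels of size at most $\ell$. For almost every choice, the resulting $\ell$-driven hypergraph is almost surely $\cF$-free, and each $k$-set is an edge with probability at least $\delta$. These conditions on the law are closed and $\Gamma$-invariant. Theorem~\ref{thm:canon} therefore gives a palette $\cP$ with $\lambda(\cP)\ge\delta$ such that $\phi_\cP$ is $\cF$-free.

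\medskip\noindent\emph{Finite palettes.}
A finite palette $Q$ defines a Borel palette of the same density: divide $[0,1]$ into $q$ equal intervals and ignore the label of $[k]$. Every hypergraph that it paints is $Q$-colorable. So if no member of $\cF$ is $Q$-colorable, the density of $Q$ is at most $\pi_\ell(\cF)$.

Conversely, let $\cF$ be finite, and let $e\ge1$ bound the number of edges of its members. Take an optimal Borel palette $\cP$. We discretize it by a Lebesgue density argument of the kind used in~\cite{ES12}. Divide $[0,1]^{\binom{[k]}{>\ell}}$ into cubes of side $1/q$. Call a cube \emph{good} if $\cP$ has relative measure greater than $1-1/e$ in it. As $q\to\infty$ through the powers of $2$, the total measure of the good cubes is at least $\lambda(\cP)-o(1)$. Let $Q\subseteq[q]^\cI$ be the projection of the set of good cubes that forgets the coordinate $[k]$. Its density is at least the total measure of the good cubes.

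Suppose that some $F\in\cF$ is $Q$-colorable. Extend the coloring to the edges of $F$ so that each edge corresponds to a good cube. Paint $\cP$ on $V(F)$ with the given order, and condition on each colored set having its label in the interval of its color. This event has positive probability. Under this conditioning, each edge of $F$ is missing with probability less than $1/e$. So $F$ appears with positive probability, contradicting the fact that $\phi_\cP$ is $\cF$-free.
\end{proof}

The concentration estimate in the lower bound is two-sided. Hence $\pi_\ell(\cF)$ does not change if the host hypergraphs are required to have the \emph{same} density on the cliques of all $\ell$-graphs, which is the property $\texttt{CliqueDisc}[\ell]$ discussed in~\cite{CR23}. In general $\UI[\ell]$ is strictly stronger than that property, but the two lead to the same Tur\'an densities.

\section{Conclusion and open problems}\label{sec:concl}

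We have shown that unique inducibility is always explained by a linear order together with independent labels. Objects of this form appear inside every structure, and they solve every uniform Tur\'an problem. Three questions remain.

Our proofs use compactness and give no bounds. How small must the constant $c$ in Theorem~\ref{thm:unavoidable} be? How many colors does a finite palette need in order to come within $\epsilon$ of $\pi_\ell(\cF)$?

For $d\ge2$, Theorem~\ref{thm:boxes} describes the hierarchy through the existence of a suitable representation. For $d=1$ there is also a description by polynomial identities in the densities, namely the symmetric locality of~\cite{CR23}. Is there a comparably explicit description for $d=2$?

Finally, we have treated only density conditions that involve all the $\ell$-subsets of an edge. There are also asymmetric conditions, such as density with respect to two of the three pairs in a triple (see~\cite{Rei20}). These impose minimum degree requirements on a palette, which our discretization does not preserve. Our argument does not decide whether finite palettes determine all of these densities.

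\end{document}
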